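\documentclass[11pt,reqno]{amsart}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\Z{\mathbf{Z}}
\def\E{\mathbf{E}}
\def\bN{\mathbf{N}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cE{\mathcal{E}}
\def\cN{\mathcal{N}}
\def\cZ{\mathcal{Z}}
\def\cD{\mathcal{D}}
\def\cI{\mathcal{I}}
\def\fS{\mathfrak{S}}
\def\ft{\mathfrak{t}}
\def\ff{\mathfrak{f}}
\def\eps{\varepsilon}

\begin{document}
\title{Recurrence of consecutive values of additive~and~multiplicative~functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If $f$ is any integer-valued additive function with $|f(p)|\le\exp((\log p)^{1-\eps})$ for large primes $p$, then every value of $f(n+1)-f(n)$ occurs infinitely often, and likewise for ratios of multiplicative functions. The solutions can be chosen so that $n(n+1)$ has no prime factor above $\exp((\log n)^{1/2+\eps})$.
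\end{abstract}

\maketitle

Erd\H{o}s and Mirsky~\cite{EM} asked whether $d(n)=d(n+1)$ infinitely often. Heath-Brown~\cite{HB} proved this, and Schlage-Puchta~\cite{SP} proved the analogue for $\omega$. Using the sieve of~\cite{GGPY}, Eberhard~\cite{Eb} showed that each positive rational recurs among the ratios $d(n+1)/d(n)$. These arguments depend on the function being constant on the primes. At the other extreme, the same question for the sum of the prime factors of $n$ is the open Ruth--Aaron problem~\cite{NPP,EP}. We show that values recur for an \emph{arbitrary} function that grows somewhat more slowly than this last example.

\begin{theorem}\label{thm:main}
Let $0<\eps<1$, and let $f$ be a function from the primes to $\Z^k$ with
\[
 |f(p)|\le\exp\bigl((\log p)^{1-\eps}\bigr)
\]
for all large $p$. For every integer $a\ge1$ there are infinitely many pairs of squarefree integers $n_1,n_2$, coprime to $a(a+1)$, such that
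\[
 (a+1)n_2=an_1+1,\qquad \sum_{p\mid n_1}f(p)=\sum_{p\mid n_2}f(p),
\]
and no prime factor of $n_1n_2$ exceeds $\exp((\log n_1)^{1/2+\eps})$.
\end{theorem}

If $f$ is additive, then $n=an_1$ satisfies $f(n+1)-f(n)=f(a+1)-f(a)$. Similarly, let $g$ be a multiplicative function with values in an abelian group. If the $g(p)$ lie in a finitely generated subgroup and their word lengths obey the bound above, then every value of $g(n+1)/g(n)$ recurs. Any finite number of functions can be treated at once. Some growth condition is needed, as $f(n)=\sum_{p\mid n}3^p$ shows. The case $\eps=0$, $f(p)=p$, $a=5$ would solve the Ruth--Aaron problem, and we do not reach it.

Even for $f=0$ the theorem goes far beyond Schinzel's result~\cite{Sch} that the largest prime factor of $n(n+1)$ is infinitely often $n^{O(1/\log\log\log n)}$ (see also~\cite{BW}). Erd\H{o}s~\cite{Er} conjectured $(\log n)^{2+\eps}$.

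Our method descends from the divisibility graphs of Tao~\cite{Tao}, Helfgott and Radziwi{\l}{\l}~\cite{HR}, and Pilatte~\cite{Pil}. It is closest to the weighted dilation graphs of~\cite{OAIa}, from which we take three ideas: to work with integers having unusually many prime factors, to free only some of the primes in a shift, and to treat the freed terms by the circle method. Our major arcs follow~\cite{MR} and Walsh~\cite{Wal}, and the use of arbitrary unimodular coefficients on the small primes also appears in Hughes~\cite{Hug}. Those works save powers of $\log x$, whereas we need to save $\exp((\log x)^{1/2-\eta})$. The new tools are Lemma~\ref{lem:count}, which controls repeated primes along a walk by grading their sizes, and Lemma~\ref{lem:level}, which deals with the characters that an arbitrary $f$ may encode. No graph estimate is quoted. The only non-classical input is the following recent theorem.

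\begin{theorem}[{\cite{OAIb}}]\label{thm:qrh}
No Dirichlet $L$-function has a zero with real part greater than $7/8$.
\end{theorem}

By the explicit formula, for $x\ge2$, real $t$, and $\chi$ primitive of conductor $q$,
\begin{equation}\label{eq:pnt}
 \sum_{p\le x}\chi(p)p^{it}\log p=1_{\chi=1}\frac{x^{1+it}}{1+it}+O\bigl(x^{7/8}\log^2(qx(2+|t|))\bigr).
\end{equation}
Characters are primitive unless a modulus is specified. They form a group, in which a product is replaced by the primitive character inducing it.

Fix $0<\eta<\min(\eps/12,1/100)$, let $L$ tend to infinity, and put $\ell=\log L$. Implied constants may depend on $\eta,\eps,f,a$. Set
\begin{gather*}
 K=\lfloor L^{1/2-\eta}\rfloor,\qquad J=\lfloor L^{1/2}\rfloor,\qquad K_0=K/\ell^2,\qquad z=L^{8K},\\
 B=10^{30},\qquad s=\lfloor \eta K/(10B)\rfloor,\qquad T=Bs.
\end{gather*}
Choose $C_0$ with $(1+\eta/8)^{C_0}>8/\eta$. Define $P_i$ for real $i\ge0$, and $Q$, by
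\[
 \log P_i=\ell^3(1+i/K_0)^{C_0},\qquad Q^{K_0}=P_K^{2K}.
\]
The \emph{lower pools} $\cP_i$ $(1\le i\le K)$ and the \emph{upper pools} $\cQ_j$ $(1\le j\le T)$ are the sets of primes in
\[
 (P_i,P_ie^{1/K}]\qquad\text{and}\qquad(Qe^{(j-1)/K},Qe^{j/K}].
\]
They are disjoint, and their members lie between $\exp(\ell^3)$ and $\exp(L^{o(1)})$. Let $U_i$ and $V_j$ be their reciprocal sums. By the prime number theorem,
\[
 K\le U_i^{-1},V_j^{-1}\le KL^{o(1)}\le L^{1/2}.
\]
A \emph{random} prime of a pool is chosen with probability proportional to $1/p$.

Split $\{1,\dots,T\}$ into $s$ blocks of size $B$. A \emph{frame} is a set $S$ consisting of one index from each block. A \emph{multiplier} for $S$ is a product of one prime from each $\cP_i$ and one from each $\cQ_j$ with $j\notin S$. Two multipliers for the same frame have ratio at most $e^2$. Let $\mu_0$ be the law of $(u,v)$ when $S$ is uniform and $u,v$ are multipliers for $S$ made of independent random primes.

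Let $L/2\le\log X\le L$. An integer is \emph{rough} if it has no prime factor up to $z$, and a function is \emph{admissible} if it is supported on the rough integers in $[X/10,10X]$. For admissible $F,G$ put
\[
 \widehat F(\chi,t)=\sum_m\frac{F(m)\chi(m)}{m^{1-it}},\qquad
 C_{\alpha,\beta}(F,G)=\alpha\beta\sum_{\beta m'-\alpha m=1}\frac{F(m)\overline{G(m')}}{\sqrt{\alpha m\cdot\beta m'}}.
\]

\begin{proposition}\label{prop:graph}
There are weights $\mu(u,v)=(1+o(1))1_{(u,v)=1}\mu_0(u,v)$, depending only on $L$ and $\eta$, with the following property. Let $\xi$ be completely multiplicative with $|\xi|=1$. Then there is a set $\cE$, the union of $L^{O(1)}$ sets $\{\chi\}\times[\tau,\tau+1]$ with $\chi$ of conductor at most $z$ and $|\tau|\le X^{1.1}$, such that
\begin{equation}\label{eq:goal}
 \Bigl|\sum_{u,v}\mu(u,v)\xi(u)\overline{\xi(v)}\,C_{\alpha u,\beta v}(F,G)\Bigr|\le e^{-s}
\end{equation}
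whenever $\alpha,\beta\le\exp(L^{1/4})$ are positive integers with no prime factor in a pool, $F,G$ are admissible and bounded by $1$, and one of $|\widehat F|$, $|\widehat G|$ is at most $z^{-4}$ throughout $\cE$.
\end{proposition}

To prove this we first write the sum as a form on a graph with short edges. A \emph{state} is a tuple $\bN=(N;q_1,\dots,q_T)$, where the integer $N$ is divisible by exactly $J$ primes of each lower pool, and $q_j\in\cQ_j$ divides $N$. The product of these $KJ$ lower primes is the \emph{label} of the state, and the $q_j$ are its \emph{marks}. Let $\lambda=\lambda(\bN)$ be the product of the label and the marks. Let $H$ be the largest possible value of $\lambda$, and let $\cN$ be the sum of $1/\lambda$ over all possible values. Then
\[
 K\le\log H\le L^{1-\eta+o(1)},\qquad 1/H\le\cN\le1.
\]

A \emph{step} is a triple $(S,D,g)$, where $S$ is a frame, $D$ is a product of $J-1$ distinct primes from each lower pool, and $g=\prod_{j\in S}g_j$ with $g_j\in\cQ_j$. It leads from $\bN$ to $\bN'$ if $D\mid N$ and $N'=N+Dg$, and then has weight
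\begin{equation}\label{eq:weight}
 B^{-s}\prod_{i}\frac1{JU_i}\prod_{j\notin S}\frac1{V_j}\prod_{j\in S}\ft_j,\qquad \ft_j=1_{q_j=q_j'=g_j}.
\end{equation}
Let $M(\bN,\bN')$ be the total weight of the steps from $\bN$ to $\bN'$. Put
\[
 \Phi(\bN)=\frac{\xi(\lambda)}{\sqrt N}F\Bigl(\frac N{\alpha\lambda}\Bigr),\qquad
 \Psi(\bN)=\frac{\xi(\lambda)}{\sqrt N}G\Bigl(\frac N{\beta\lambda}\Bigr),
\]
so that $\|\Phi\|_2^2,\|\Psi\|_2^2\ll\cN$. Write $\langle M\rangle=\sum\Phi(\bN)M(\bN,\bN')\overline{\Psi(\bN')}$, and likewise for other matrices.

The nonzero terms of $\langle M\rangle$ have $N=Dg\cdot\alpha um$ and $N'=Dg\cdot\beta vm'$, where $u,v$ are multipliers coprime to $D$ and $\beta vm'-\alpha um=1$. Hence the sum in \eqref{eq:goal} equals $\alpha\beta\langle M\rangle/\cN$ if, for coprime multipliers $u,v$ for $S$, we define
\[
 \mu(u,v)=\frac{B^{-s}}{\cN uv}\prod_i\frac1{JU_i}\prod_{j\notin S}\frac1{V_j}\prod_{j\in S}V_j\sum_{(D,uv)=1}\frac1D.
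\]
Since pool primes exceed every fixed power of $L$, the last sum is asymptotic to $\prod_iU_i^{J-1}/(J-1)!$, and $\cN\sim\prod_i(U_i^J/J!)\prod_jV_j$. So $\mu$ has the stated form, and it suffices to show that $\langle M\rangle\ll e^{-2s}\cN$.

Call $\ft_j$ the \emph{tied} factor and $\ff_j=1/(g_jV_j^2)$ the \emph{free} factor. For a set $E$ of blocks, define $M_E$ by replacing $\ft_j$ in \eqref{eq:weight} with $\ft_j-\ff_j$ in the blocks of $E$, and with $\ff_j$ in the other blocks. Then $M=\sum_EM_E$.

Suppose first that $|E|\ge s/2$. We bound $M_E$ by counting walks of length
\[
 R=2\lfloor L^{1/2+\eta/2}\rfloor.
\]
Note that $sR\asymp L^{1-\eta/2}$ is much larger than $\log H$. A \emph{record} consists of
\begin{itemize}
\item steps $(S_\nu,D_\nu,g_\nu)$ for $1\le\nu\le R$, where $g_\nu=\prod_{j\in S_\nu}g_{\nu,j}$;
\item for each $j\in S_\nu$, a choice of one term, tied or free, of its factor in $M_E$;
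\item labels $\lambda_\nu$ and marks $q_{\nu,j}$ for $0\le\nu\le R$, such that $D_\nu$ divides $\lambda_{\nu-1}$ and $\lambda_\nu$, and $q_{\nu-1,j}=q_{\nu,j}=g_{\nu,j}$ whenever $(\nu,j)$ is tied.
\end{itemize}
Its \emph{positions} are $x_0=0$ and $x_\nu=x_{\nu-1}+(-1)^{\nu-1}D_\nu g_\nu$. We say that time $\nu$ \emph{carries} the primes of $\lambda_\nu$ and the marks $q_{\nu,j}$, and we let $\Pi$ be the product of the distinct primes carried at some time. The signed weight $w$ of the record is the product of the chosen terms of the step weights. We leave the factors $B^{-s}$ out of $w$ and regard them as the probabilities of the frames.

A record \emph{occurs at} $N$ if every $(N+x_\nu;q_{\nu,1},\dots,q_{\nu,T})$ is a state with label $\lambda_\nu$. This requires the record to be \emph{consistent}, meaning that
\begin{itemize}
\item if $\nu$ and $\nu'$ both carry $p$, then $x_\nu\equiv x_{\nu'}\pmod p$;
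\item if $p\mid\lambda_\nu$ and $x_\nu\equiv x_{\nu'}\pmod p$, then $p\mid\lambda_{\nu'}$.
\end{itemize}
The \emph{variables} of a record are, in order, the marks at time $0$, and then for each $\nu$ the primes $g_{\nu,j}$ with $(\nu,j)$ free, followed by the marks $q_{\nu,j}$ with $(\nu,j)$ not tied (including all $j\notin S_\nu$). Let $c$ be the number of variables equal to an earlier variable. A record has at most $L$ variables and at most $L$ distinct lower primes, and $\Pi=X^{o(1)}$.

\begin{lemma}\label{lem:count}
Let $Z\ge1$ be a constant. The sum of $|w|Z^c/\Pi$ over the consistent records with a given sequence of frames is at most $3^{sR}$.
\end{lemma}

\begin{proof}
Time $0$ contributes $\cN\le1$. Fix everything before step $\nu$. We show that summing over this step costs a factor at most $2^se^{o(K)}$, which is at most $3^s$. The factor $2^s$ accounts for the choice of terms.

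The \emph{new} primes at time $\nu$ are the primes of $\lambda_\nu/D_\nu$ and the marks that are not tied. A new prime is a \emph{return} if it was carried at an earlier time and does not divide $g_\nu$. Attach the factor $1/U_i$ or $1/V_j$ to each new prime, and $1/(g_{\nu,j}V_j)$ to each free prime. This leaves a factor $J^{-K}$. A new prime $p$ that has not been carried before also receives $1/p$ from $1/\Pi$.

In an upper pool without a return, the sum over its variables at this step is at most $1+O(L^3/Q)$. Indeed, the choices which do not increase $c$ contribute at most $1$. In any other choice, some variable that comes with its own reciprocal is confined to $L$ values. If $\rho'$ upper pools have returns, then these returns can be chosen in at most $(TR)^{\rho'}\le L^{\rho'}$ ways, and each costs $O(Z/V_j)$, including the sum over a free prime. So the upper pools contribute $O(L^{2\rho'})$ for each value of $\rho'$.

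Now fix the upper variables, and hence $g_\nu$. Write $\lambda_{\nu-1}/D_\nu=d=d_1\cdots d_K$ with $d_i\in\cP_i$. There are $J^K$ choices for $d$. Each determines $x_\nu$, and so by consistency determines the lower returns. Let $\rho(d)$ be their number. A lower pool without a return contributes at most $1$. It remains to bound
\begin{equation}\label{eq:drop}
 J^{-K}\sum_d(KL^{o(1)})^{\rho(d)},
\end{equation}
summed over those $d$ which extend to a consistent record.

No return $p$ divides $\lambda_{\nu-1}g_\nu$; in particular $d_i$ cannot return, because $d_i\nmid x_\nu-x_{\nu-1}$. If $p$ was carried at time $\nu'<\nu$, then $x_\nu\equiv x_{\nu'}\pmod p$ gives
\[
 d\,(x_{\nu'}-x_{\nu-1})\equiv(-1)^{\nu-1}\lambda_{\nu-1}g_\nu\not\equiv0\pmod p.
\]
Thus \emph{a return $p$ determines $d$ modulo $p$}.

If $\rho'\ge K_0$, the product of the upper returns is at least $P_K^{2K}$, which exceeds every $d$. So at most one $d$ is possible, and these values of $\rho'$ contribute
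\[
 \ll L^{2T}(KL^{o(1)}/J)^K\le L^{\eta K/5-\eta K+o(K)}\le1.
\]
The values $\rho'<K_0$ cost $O(L^{2K_0})=e^{o(K)}$, and the terms of \eqref{eq:drop} with $\rho(d)<K_0$ contribute at most $L^{K_0}=e^{o(K)}$.

Finally consider the $d$ with $\rho(d)=\rho\ge K_0$. Put $\gamma=\eta/4$ and $\rho_1=\lfloor(1-2\gamma)\rho\rfloor$. The largest $\lceil\gamma\rho\rceil$ lower returns can be chosen in at most $L^{\gamma\rho+1}$ ways, and they lie in pools of index greater than $(1-\gamma)\rho$. Since
\[
 \frac{\log P_{(1-\gamma)\rho}}{\log P_{\rho_1}}\ge(1+\gamma/2)^{C_0}>\frac2\gamma,
\]
their product exceeds $P_{\rho_1}^{2\rho}\ge d_1\cdots d_{\rho_1}$. So these returns, together with the $d_i$ for $i>\rho_1$, determine $d$. Such $d$ therefore contribute to \eqref{eq:drop} at most
\[
 L^{\gamma\rho+1}J^{-\rho_1}(KL^{o(1)})^\rho\le L^{(2\gamma-\eta+o(1))\rho}\le1.
\]
There are at most $K$ values of $\rho$, and the lemma follows.
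\end{proof}

\begin{lemma}\label{lem:trace}
Let $|E|\ge s/2$ and $Y=\lfloor XH^2\rfloor$. Let $M_{E,N_0}$ be the restriction of $M_E$ to the states with $N_0<N\le N_0+2H$. Then
\[
 \frac1Y\sum_{1\le N_0\le Y}\|M_{E,N_0}\|^R\le8He^{-4sR}.
\]
\end{lemma}

\begin{proof}
Bound the $R$th power of the norm by the trace of $(M_{E,N_0}M_{E,N_0}^*)^{R/2}$. Fix the starting point $N_0+x$, with $0<x\le2H$. Its contribution is the average over the frames of the sum of $w$ over certain records occurring at $N_0+x$. These are the records with $0<x+x_\nu\le2H$ for all $\nu$, and with the same position, label and marks at times $0$ and $R$.

A consistent record occurs at $N$ precisely when $N$ lies in one class modulo $\Pi$ and avoids the classes $-x_\nu$ modulo each lower prime not dividing $\Pi$. The density of such $N$ is $\vartheta/\Pi$, where $\vartheta\le1$ depends only on the steps and labels. The avoided classes have total density at most $R+1$. Apply the Bonferroni inequalities, truncated at about $L^{1-\eta/4}$ primes. There are $X^{o(1)}$ remainder terms, so the proportion of $N_0\le Y$ for which the record occurs is
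\[
 \bigl(\vartheta+O(\exp(-L^{1-\eta/4}))\bigr)/\Pi.
\]
By Lemma~\ref{lem:count} the errors contribute at most $e^{-4sR}$. We divide the sum of $w\vartheta/\Pi$ into three parts, and show that each is also at most $e^{-4sR}$ in modulus.

Call $(\nu,j)$ \emph{isolated} if $1<\nu<R$, the block of $j$ is in $E$, and $j\in S_\nu\setminus(S_{\nu-1}\cup S_{\nu+1})$. If fewer than $sR/4$ pairs are isolated, then there are at least $sR/10$ choices of a time $\nu$ and a block in which $S_\nu$ agrees with $S_{\nu-1}$. This has probability at most $2^{sR}B^{-sR/10}$. By Lemma~\ref{lem:count} these frames contribute at most $(6/1000)^{sR}$.

An isolated pair owns the variable $q_{\nu-1,j}$ if it is tied, and the three variables $q_{\nu-1,j},g_{\nu,j},q_{\nu,j}$ if it is free. No variable has two owners. Call the pair \emph{fresh} if each of its variables differs from every other variable of the record. If at least $sR/8$ isolated pairs are not fresh, then $c\ge sR/16$. These records contribute at most $3^{sR}Z^{-sR/16}$, which is small enough for a suitable constant $Z$.

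Each remaining record has $n\ge sR/8$ fresh pairs. Group together the records that have the same fresh pairs and differ only in the terms chosen at those pairs and in the corresponding marks $q_{\nu-1,j},q_{\nu,j}$. The positions, $\vartheta$, consistency, and the data at times $0$ and $R$ are constant on a group. Each group has exactly one member in which all fresh pairs are tied. Let $\mathcal O$ be the set of values of its variables. The other members arise by making some fresh pairs free and giving each of these two marks $p,p'$, all distinct and outside $\mathcal O$. Such a change replaces the factor $1/g_{\nu,j}$ of $w/\Pi$ by
\[
 -\frac1{g_{\nu,j}}\cdot\frac1{pV_j}\cdot\frac1{p'V_j}.
\]
So draw two independent random primes from the relevant pool for each fresh pair. The sum over the group is the term of its tied member multiplied by
\[
 \E\sum_{I\subseteq\{1,\dots,n\}}(-1)^{|I|}\,1_{\text{the primes drawn for $I$ are distinct and outside $\mathcal O$}}.
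\]
The inner sum vanishes if, for some pair, each of its two primes is drawn only once and lies outside $\mathcal O$. Otherwise at least $n/2$ of the $2n$ draws repeat an earlier draw or fall in $\mathcal O$. This has probability at most $4^n(L^2/Q)^{n/2}$, so the expectation has modulus at most $L^{-n}$. By Lemma~\ref{lem:count} the third part is at most $3^{sR}L^{-sR/8}$.
\end{proof}

Steps have length at most $H$. Hence $H\langle M_E\rangle$ is the sum over $N_0\le Y$ of the form of $M_{E,N_0}$, evaluated on the restrictions of $\Phi$ to $(N_0,N_0+H]$ and of $\Psi$ to $(N_0,N_0+2H]$. By Cauchy--Schwarz, the $N_0$ with $\|M_{E,N_0}\|\le e^{-3s}$ contribute $O(e^{-3s}\cN)$ to $\langle M_E\rangle$. For the other $N_0$ we have $\|M_{E,N_0}\|\le e^{3sR}\|M_{E,N_0}\|^R$. Each $N$ belongs to at most one state in the support of $\Phi$, and likewise for $\Psi$, so both restrictions have squared norm $O(H/X)$. By Lemma~\ref{lem:trace} these $N_0$ contribute $O(H^3e^{-sR})$, which is also $O(e^{-3s}\cN)$. Therefore
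\[
 \sum_{|E|\ge s/2}\langle M_E\rangle\ll e^{-2s}\cN.
\]

Before treating the other sets $E$ we define $\cE$. Choose a constant $A_0$ with $(2L^{-A_0})^{s/4}\le z^{-4}$. Consider the pairs $(\chi,t)$, of conductor at most $z$ and with $|t|\le X^{1.1}$, for which
\begin{equation}\label{eq:large}
 \Bigl|\sum_{p\in\cQ_j}\xi(p)\chi(p)p^{-1+it}\Bigr|>L^{-A_0}
\end{equation}
for some $j$. Take $n$ such pairs with the same $j$, any two having $\chi\ne\chi'$ or $|t-t'|\ge L^{3A_0}$. For any two of them, \eqref{eq:pnt} gives
\[
 \sum_{p\in\cQ_j}\chi(p)\overline{\chi'(p)}p^{-1+i(t-t')}\ll L^{-3A_0}.
\]
Adding the sums in \eqref{eq:large} with suitable phases and applying Cauchy--Schwarz, we get $n^2L^{-2A_0}\le n+O(n^2L^{-3A_0})$, so $n\ll L^{2A_0}$. Thus all the pairs satisfying \eqref{eq:large} are covered by a set $\cE$ of the required shape.

Now $\sum_{|E|<s/2}M_E$ is a signed sum of at most $3^s$ matrices in which every block has either the tied or the free factor, and more than $s/2$ blocks are free. In one such matrix fix $S$, $D$, and the product $g'$ of the tied primes. Let $I\subseteq S$ be the set of free indices, and put $h=\prod_{j\in I}g_j$. On writing $N=Dg'n$, what remains is a multiple of
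\begin{equation}\label{eq:free}
 \sum_h\frac1h\sum_n\phi(n)\overline{\phi'(n+h)},\qquad
 \phi(n)=\frac1{\sqrt n}\sum_{\alpha um=n}\xi(u)F(m).
\end{equation}
Here $u$ runs over the products of one prime not dividing $D$ from each pool that is not tied, and $\phi'$ is formed in the same way from $\beta$ and $G$. The coefficients of these multiples, summed over $S,D,g'$, come to
\[
 \ll\cN\prod_iU_i^{-2}\prod_jV_j^{-3}\le\cN L^{2K}.
\]
So it is enough to show that \eqref{eq:free} is $O(L^{-3K})$.

We have $\|\phi\|_2,\|\phi'\|_2\ll1$. As the pools are narrow, $h\asymp h_0$ for some $h_0$, and $\phi$ is supported on $n\asymp n_0$ for some $n_0=X^{1+o(1)}$. Write $e(\theta)=e^{2\pi i\theta}$ and express \eqref{eq:free} as an integral over the circle. The variable $h$ is a product of two independent variables, of sizes $H_1,H_2\ge Q^{s/5}\ge z^{100}$. If $|\theta-l/q|\le q^{-2}$ and $(l,q)=1$, Vinogradov's bilinear estimate~\cite[Chapter~13]{IK} gives
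\[
 \sum_h\frac{e(h\theta)}h\ll\Bigl(\frac1q+\frac1{H_1}+\frac1{H_2}+\frac q{h_0}\Bigr)^{1/2}\log(2qh_0).
\]
Put $\Delta=h_0/z$. By Dirichlet's theorem the left side is $O(Lz^{-1/2})$ outside the arcs $|\theta-l/q|\le1/\Delta$ with $q\le z$. By Parseval, the part of the integral outside these arcs is acceptable.

By symmetry assume that $|\widehat F|\le z^{-4}$ on $\cE$. There are at most $z^2$ arcs, so by Cauchy--Schwarz it suffices to bound the integral of $|\sum_n\phi(n)e(n\theta)|^2$ over each arc by $O(z^{-3})$. Write $u=u_0u_1$ with $u_0=(u,q)$, and split according to $u_0$. Since $u$ is squarefree and $m$ is rough, $u_1m$ is coprime to $q$. Expand $e(l\alpha u_0\cdot u_1m/q)$ in characters $\chi$ modulo $q$. This writes $\phi(n)e(ln/q)$ as a combination, with coefficients bounded by $1$, of at most $z^2$ sequences
\[
 \phi_1(n)=\frac1{\sqrt n}\sum_{\alpha u_0u_1m=n}\xi(u_1)\chi(u_1m)F(m).
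\]
Put $\cD(t)=\sum_n\phi_1(n)n^{-1/2+it}$. Gallagher's lemma~\cite[Lemma~1]{Gal} and the usual Parseval bound for short sums (see the proof of~\cite[Lemma~14]{MR}) give
\begin{align*}
 \int_{|\theta|\le1/\Delta}\Bigl|\sum_n\phi_1(n)e(n\theta)\Bigr|^2d\theta
 &\ll\frac1{\Delta^2}\int\Bigl|\sum_{x<n\le x+\Delta/2}\phi_1(n)\Bigr|^2dx\\
 &\ll\int|\cD(t)|^2\min\Bigl(1,\frac{n_0}{\Delta|t|}\Bigr)^2dt.
\end{align*}
We need the last integral to be $O(z^{-7})$.

The polynomial $\cD$ is the product of $\alpha^{-1+it}\widehat F(\chi^*,t)$, where $\chi^*$ induces $\chi$, and one factor for each pool that is not tied. This factor is $p^{-1+it}$ if the pool contains a prime $p\mid u_0$, and is $\sum_{p\nmid D}\xi(p)\chi(p)p^{-1+it}$ over the pool otherwise. The $t$ with $(\chi^*,t)\in\cE$ contribute at most $z^{-8}L^{O(1)}$. By the mean value theorem for Dirichlet polynomials, the $t$ with $|t|>X^{1.1}$ contribute $O(\Delta^{-2})$.

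For the remaining $t$, write $\cD=\cD_1\cD_2$, where $\cD_1$ is the product of the factors of $\lceil s/4\rceil$ of the pools indexed by $I$. Then $\cD_1$ is supported on integers of some size $h_1\le\Delta$. Since \eqref{eq:large} fails and $q$ has fewer than $L$ prime factors, $|\cD_1(t)|\le(2L^{-A_0})^{s/4}\le z^{-4}$. The polynomial $\cD_2$ is supported on $n\asymp n_0/h_1$ and has coefficients at most $1/n$. The mean value theorem therefore bounds its weighted integral by $O(1+h_1/\Delta)=O(1)$. So these $t$ contribute $O(z^{-8})$, and Proposition~\ref{prop:graph} is proved.

\medskip

The proposition will let us replace a set by a combination of characters, so we next evaluate correlations of characters. Call a quantity \emph{negligible} if it is $O(z^{-A})$ for every fixed $A$. Let $\chi,\chi'$ have conductors of size $X^{o(1)}$ with no prime factor above $z$. Put
\[
 \chi^\sharp(m)=\varrho^{-1}\overline{\chi(m)}\,1_{m\text{ rough}},\qquad\varrho=\prod_{p\le z}(1-1/p).
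\]
For coprime $\alpha,\beta$, let $\fS_{\alpha,\beta}(\chi,\chi')$ be the mean of the periodic function $\chi^\sharp(m)\overline{\chi'^\sharp(m')}$ along the progression of solutions of $\beta m'-\alpha m=1$. Then $|\fS_{\alpha,\beta}|\le\varrho^{-2}\le L$. This mean is a product of local means. Comparing them shows that, if an odd prime $p\le z$ divides neither $\alpha\beta$ nor the two conductors, then
\begin{equation}\label{eq:scale}
 \fS_{p\alpha,\beta}=\frac{p-1}{p-2}\,\chi(p)\,\fS_{\alpha,\beta},\qquad
 \fS_{\alpha,p\beta}=\frac{p-1}{p-2}\,\overline{\chi'(p)}\,\fS_{\alpha,\beta}.
\end{equation}

\begin{lemma}\label{lem:sieve}
Let $\alpha,\beta\le X^{o(1)}$ be coprime, with $\alpha\beta$ even. Let $|t|,|t'|\le4X^{1.1}$, and let $I\subseteq[\alpha X/10,10\alpha X]$ be an interval. Up to negligible errors,
\begin{align*}
 \sum_{X/10\le m\le10X}\frac{\chi^\sharp(m)\chi'(m)}{m^{1-it}}&=1_{\chi=\chi'}\int_{X/10}^{10X}\frac{dx}{x^{1-it}},\\
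 \alpha\beta\sum_{n=\alpha m=\beta m'-1\in I}\frac{\chi^\sharp(m)\overline{\chi'^\sharp(m')}}{n^{1/2+it}(n+1)^{1/2-it'}}
 &=\fS_{\alpha,\beta}(\chi,\chi')\int_I\frac{dx}{x^{1/2+it}(x+1)^{1/2-it'}}.
\end{align*}
\end{lemma}

\begin{proof}
Split the progression of summation into classes modulo the product of the conductors. In each class apply the fundamental lemma of the sieve~\cite[Lemma~6.3]{IK}, in dimension at most $2$ and with level $X^{1/100}$. It replaces roughness by a signed sum of at most $X^{1/50}$ congruence conditions. The mean absolute error is $O(\exp(-c_0L/\log z))$ for some $c_0>0$, which is negligible since $\log z\le L^{1/2-\eta/2}$.

Over any interval of one of the resulting progressions, a sum of $n^{i\tau}$ with $|\tau|\le8X^{1.1}$ differs from the corresponding integral by $O(X^{3/4+o(1)})$. This follows from Euler summation if $|\tau|\le X^{1/2}$, and from van der Corput's second derivative test otherwise. The factor $(1+1/n)^{it'}$ has total variation $O(X^{0.1})$. After partial summation the total error from this step is $O(X^{-1/10})$.
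\end{proof}

We now turn to $f$, and write $f(n)=\sum_{p\mid n}f(p)$ for squarefree $n$. On primes of size $L^{100}$ the function $f$ takes only $L^{o(1)}$ values, and this limits the structure of its level sets.

\begin{lemma}\label{lem:level}
There are a set $\cZ$ of at least $L^{99}$ primes in $(L^{100},2L^{100}]$, and a group $\Gamma$ of $L^{o(1)}$ characters generated by at most $\ell$ characters of conductor at most $z$, with the following properties. The function $f$ is constant on $\cZ$, and every member of $\Gamma$ is constant and nonzero on $\cZ$. If $\chi$ has conductor at most $z$ and $|t|\le e^{2L}$, then
\begin{equation}\label{eq:gap}
 \bigl|\E_{p\in\cZ}\chi(p)p^{it}\bigr|\le1-L^{-2\eta}
\end{equation}
unless $\chi\in\Gamma$ and $|t|\le L^{-\eta/2}$.
\end{lemma}

\begin{proof}
Let $\E'$ be the average over all primes in the interval, and let $\delta$ be the relative density of $\cZ$ among them. By \eqref{eq:pnt}, for conductors and $|t|$ up to $e^{3L}$,
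\begin{equation}\label{eq:small}
 \E'\chi(p)p^{it}\ll1_{\chi=1}/(1+|t|)+L^{-8}.
\end{equation}
Start with a level set of $f$ of density $\delta_0=L^{-o(1)}$, and with $\Gamma$ trivial. Whenever some $\chi\notin\Gamma$ of conductor at most $z$ takes one nonzero value on at least two thirds of $\cZ$, restrict $\cZ$ to that value and adjoin $\chi$ to $\Gamma$. After $j$ rounds, $\delta\ge(2/3)^j\delta_0$ and $|\Gamma|\ge2^j$.

Suppose that $j\le\ell$, and that distinct $\chi_1,\dots,\chi_n\in\Gamma$ take the values $c_1,\dots,c_n$ on $\cZ$. Then
\[
 \delta n^2\le\E'\Bigl|\sum_i\overline{c_i}\chi_i(p)\Bigr|^2\le n+O(n^2L^{-8}),
\]
so $|\Gamma|\le2/\delta$. Hence $(4/3)^j\le2/\delta_0$. The process therefore stops after $o(\ell)$ rounds, with $\delta=L^{-o(1)}$ and $|\Gamma|=L^{o(1)}$.

Suppose that \eqref{eq:gap} fails. Then $\E_\cZ|\chi(p)p^{it}-\zeta|\le2L^{-\eta}$ for some $\zeta$ of modulus $1$. With $n=\lceil10/\delta\rceil$, it follows that
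\[
 \E_\cZ|\chi(p)^hp^{iht}-\zeta^h|\le L^{-\eta+o(1)}\qquad(1\le h\le n).
\]
Thus $\E'|\sum_{h\le n}\zeta^{-h}\chi(p)^hp^{iht}|^2\ge\delta n^2/2$. Expanding the square and using \eqref{eq:small}, we find $1\le h\le n$ with $\chi^h=1$ and $|ht|\le L^{o(1)}$.

The $x\in(L^{100},2L^{100}]$ with $|x^{iht}-\zeta^h|\le\gamma\min(1,|ht|)$ form $L^{o(1)}$ intervals of total length $O(\gamma L^{100})$. If $\gamma$ is a small constant times $\delta$, then by \eqref{eq:pnt} they contain at most half of $\cZ$. So $\delta\min(1,|ht|)\le L^{-\eta+o(1)}$, which gives $|t|\le L^{-\eta+o(1)}$. Consequently $\chi$ has mean distance at most $L^{-\eta+o(1)}$ from a unimodular constant on $\cZ$. Its nonzero values are $h$th roots of unity, so one of them is taken on almost all of $\cZ$. Therefore $\chi\in\Gamma$.
\end{proof}

Put $r=\lfloor L^{3\eta}\rfloor$. Partition $\cZ$ into $2r$ parts of size at least $L^{90}$, such that for all $(\chi,t)$ in the range of the lemma the mean of $\chi(p)p^{it}$ on each part is within $1/L$ of its mean on $\cZ$. A random partition does this, by Hoeffding's inequality applied on a net of $e^{O(L)}$ pairs $(\chi,t)$. Choose one prime uniformly from each part. Let $b$ be the product of the first $r$ of them, and $b'$ the product of the others. Then $f(b)=f(b')$.

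If $n$ is coprime to the conductors in $\Gamma$, its \emph{class} is the homomorphism $\chi\mapsto\chi(n)$ on $\Gamma$. All the $b$ and $b'$ have the same class. We claim that there is a class such that
\begin{equation}\label{eq:match}
 \mu\{(u,v):f(u)=f(v),\ u\text{ and }v\text{ lie in this class}\}\ge\exp(-L^{o(1)}).
\end{equation}
Sort the primes of each pool into types according to their class and their value of $f$. A pool of primes of size $P$ has $P^{o(1)}$ types. Discard the primes dividing a conductor in $\Gamma$, and the types with fewer than $L^2$ members. A random multiplier avoids the discarded primes with probability $1-o(1)$, and there are $\exp(L^{o(1)})$ possibilities for its class and its value of $f$. By the pigeonhole principle and Cauchy--Schwarz over the frames, both $u$ and $v$ avoid the discarded primes and realize one fixed possibility with $\mu_0$-probability $\exp(-L^{o(1)})$. Given the types of all their primes, $u$ and $v$ are then coprime with probability $1-o(1)$. This proves \eqref{eq:match}. Call the pairs counted there \emph{matched}.

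Next let $y=\exp(L^{1/2+3\eta})$ and $h=\lfloor L/\log y\rfloor$. By \eqref{eq:pnt} the primes in $(y/2,y]$ are equidistributed among the classes. So at least $y^hL^{-2h}$ products $m$ of $h$ distinct such primes have the class that makes $bum$ trivial for matched $u$. On these products $f$ takes $\exp(O(L^{1/2-3\eta}))$ values, because $(1/2+3\eta)(1-\eps)\le1/2-3\eta$. Hence there are an $X$ with $L/2\le\log X\le L$, and a set $A\subseteq[X,2X]$ of these products, such that $f$ is constant on $A$ and
\[
 \sigma:=\sum_{m\in A}\frac1m\ge\exp(-L^{1/2-2\eta}).
\]
The function $F=1_A$ is admissible. For $\theta\in[0,1]^k$ put
\[
 \Sigma(\theta)=\E_{b,b'}\prod_{p\mid bb'}\frac{p-2}{p-1}\sum_{u,v}\mu(u,v)\,e\bigl(\theta\cdot(f(u)-f(v))\bigr)\,C_{abu,(a+1)b'v}(F,F).
\]
We will show that $\int\Sigma(\theta)\,d\theta\ne0$.

Fix $\theta$, and let $\cE$ be given by Proposition~\ref{prop:graph} for $\xi(p)=e(\theta\cdot f(p))$. Enlarge $\cE$ by $\Gamma\times[-1,1]$. Let $\kappa$ be the probability density proportional to $(\sin(t/n)/(t/n))^n$, where $n=2\lceil L\rceil$. Its Fourier transform is supported in $[-1,1]$, and its mass outside $[-L^2,L^2]$ is $O(e^{-L})$. For each $\chi$ occurring in $\cE$, let $\psi_\chi$ be the convolution of $\kappa$ with the indicator of the $L^2$-neighbourhood of $\{t:(\chi,t)\in\cE\}$. Then $0\le\psi_\chi\le1$, $\int\psi_\chi\le L^{O(1)}$, and $\psi_\chi(t)=1+O(e^{-L})$ on $\cE$. The mass of $\psi_\chi$ in $|t|>2X^{1.1}$ is negligible. Define
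\[
 w_\chi(x)=\frac1{2\pi}\int\psi_\chi(t)\widehat F(\chi,t)x^{-it}\,dt,\qquad F_1(m)=\sum_\chi\chi^\sharp(m)w_\chi(m).
\]
Each $w_\chi$ is supported in $[X/e,2eX]$, so $F_1$ is admissible, and $|F_1|\le L^{O(1)}$. By the first part of Lemma~\ref{lem:sieve} and Mellin inversion, $\widehat F-\widehat F_1$ is negligible on $\cE$.

Apply Proposition~\ref{prop:graph} to $(F-F_1,F)$ and to $(F_1,F-F_1)$, after dividing by $L^{O(1)}$. It shows that replacing $F$ by $F_1$ changes $\Sigma(\theta)$ by $O(e^{-s/2})$. By the second part of Lemma~\ref{lem:sieve}, for the coefficients occurring in $\Sigma(\theta)$ we have, up to a negligible error,
\begin{equation}\label{eq:expand}
 C_{\alpha,\beta}(F_1,F_1)=\sum_{\chi,\chi'}\fS_{\alpha,\beta}(\chi,\chi')\,\cI_{\alpha,\beta}(w_\chi,w_{\chi'}),
\end{equation}
where
\[
 \cI_{\alpha,\beta}(W,W')=\int_0^\infty W\Bigl(\frac x\alpha\Bigr)\overline{W'\Bigl(\frac{x+1}\beta\Bigr)}\frac{dx}{\sqrt{x(x+1)}}.
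\]
With norms taken in $L^2(dx/x)$, we have $|\cI_{\alpha,\beta}(W,W')|\le\|W\|\|W'\|$. Also $\|w_\chi\|\le\sigma L^{O(1)}$ by Plancherel.

Now average a term of \eqref{eq:expand} over $b$ and $b'$. Suppose that one prime of $b$ ranges over primes dividing neither conductor. By \eqref{eq:scale} and our choice of weights, averaging over this prime removes it from $\alpha$ and multiplies the integrand of $w_\chi$ by the mean of $\chi(p)p^{it}$. The same holds for $b'$, $\beta$ and $\chi'$.

First let $\chi\notin\Gamma$ or $\chi'\notin\Gamma$. At most $L$ primes divide one of the two conductors. Condition on which primes of $bb'$ are among these, and on their values. The probability that there are more than $r/2$ of them is at most $e^{-r}$. Otherwise \eqref{eq:gap} applies, up to an error $O(1/L)$, to at least $r/2$ of the means. So all these terms together contribute $O(\sigma^2\exp(-L^\eta/5))$.

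Now let $\chi,\chi'\in\Gamma$. No prime of $\cZ$ divides their conductors. Let $c_\chi$ be the constant value of $\chi(bm)$ for $m\in A$. By \eqref{eq:gap} for the trivial character, the average of $\chi(b)w_\chi(x/b)$ is within $O(\sigma\exp(-L^\eta/5))$ in norm of $c_\chi W(x)$, where
\[
 W(x)=\frac1{2\pi}\int_{|t|\le L^{-\eta/2}}\widehat F(1,t)\,\E(b^{it})\,x^{-it}\,dt.
\]
Define $W'$ in the same way from $b'$. Neither function depends on $\theta$. We have shown that
\begin{multline}\label{eq:final}
 \Sigma(\theta)=\sum_{u,v}\mu(u,v)\,e\bigl(\theta\cdot(f(u)-f(v))\bigr)\,\mathfrak s(u,v)\,\cI_{au,(a+1)v}(W,W')\\
 +O\bigl(\sigma^2\exp(-L^\eta/6)\bigr),
\end{multline}
where
\[
 \mathfrak s(u,v)=\sum_{\chi,\chi'\in\Gamma}c_\chi\overline{c_{\chi'}}\,\fS_{au,(a+1)v}(\chi,\chi').
\]

Consider first the factor $\cI$. The function $W$ is within $O(\sigma\exp(-L^\eta/5))$ in norm of a function vanishing below $X/10$, while $W'$ and $x\,dW'/dx$ are $O(\sigma)$. So we may replace $x+1$ by $x$ in $\cI$, at a cost $O(\sigma^2\exp(-L^\eta/5))$. By Plancherel the result is
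\[
 \frac1{2\pi}\int_{|t|\le L^{-\eta/2}}|\widehat F(1,t)|^2\,\E(b^{it})\,\overline{\E(b'^{it})}\,\Bigl(\frac{au}{(a+1)v}\Bigr)^{it}dt.
\]
In this range $|\widehat F(1,t)|\sim\sigma$, the last factor is $1+o(1)$, and
\[
 \E(b^{it})\,\overline{\E(b'^{it})}=|\E_\cZ p^{it}|^{2r}+O(r/L).
\]
The first term on the right is $\gg1$ for $|t|\le1/r$. Hence $\operatorname{Re}\cI_{au,(a+1)v}(W,W')\gg\sigma^2/r$ for all $(u,v)$ in the support of $\mu$.

By orthogonality, $\mathfrak s(u,v)$ is $|\Gamma|^2\varrho^{-2}$ times the density of the solutions $(m,m')$ with both entries rough and in the class $(c_\chi)$. So $\mathfrak s(u,v)\ge0$. For matched $(u,v)$ we have $c_\chi\chi(u)=c_\chi\chi(v)=1$, and \eqref{eq:scale} gives
\[
 \mathfrak s(u,v)\ge\sum_{\chi,\chi'\in\Gamma}\fS_{a,a+1}(\chi,\chi').
\]
The right side is again the mean of a nonnegative function, now over the pairs $(m,m')=((a+1)j+1,\,aj+1)$ with $j\in\Z$. Put
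\[
 p_0=a+100|\Gamma|^4,\qquad q_0=|\Gamma|\prod_{p\le p_0}p^2=\exp(L^{o(1)}),
\]
and keep only the multiples $j$ of $q_0$. Every character in $\Gamma$ has order dividing $|\Gamma|$. Its components at primes $p\le p_0$ are therefore trivial on these $m$ and $m'$, and its component at a prime $p>p_0$ has conductor dividing $p$.

At a prime $p_0<p\le z$, the local mean is $1-2/p$ if the components of $\chi$ and $\chi'$ are both trivial. Otherwise it is a normalized Jacobi sum, of modulus at most $p^{-1/2}$. So each pair $(\chi,\chi')$ contributes either exactly
\[
 q_0^{-1}\varrho^{-2}\prod_{p_0<p\le z}(1-2/p),
\]
as the trivial pair does, or at most $2p_0^{-1/2}\le1/(5|\Gamma|^2)$ times this in modulus. Thus $\mathfrak s(u,v)\gg1/q_0$ for matched pairs.

Integrating \eqref{eq:final} over $\theta$ and using \eqref{eq:match}, we obtain
\[
 \operatorname{Re}\int\Sigma(\theta)\,d\theta\ge\sigma^2\bigl(\exp(-L^{o(1)})-O(\exp(-L^\eta/6))\bigr)>0.
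\]
Hence there are $b,b',u,v$ and $m,m'\in A$ with $f(u)=f(v)$ and $(a+1)b'vm'=abum+1$. The integers $n_1=bum$ and $n_2=b'vm'$ are squarefree and coprime to $a(a+1)$, and $f(n_1)=f(n_2)$. Their prime factors are at most $\exp(L^{1/2+3\eta})$, while $\log n_1\ge L/2$. Letting $L$ tend to infinity gives Theorem~\ref{thm:main}.

\begin{thebibliography}{GGPY11}

\bibitem[BW98]{BW} A. Balog and T. D. Wooley, \emph{On strings of consecutive integers with no large prime factors}, J. Austral. Math. Soc. Ser. A \textbf{64} (1998), 266--276.

\bibitem[Ebe25]{Eb} S. Eberhard, \emph{Ratios of consecutive values of the divisor function}, arXiv preprint (May 2025).

\bibitem[EM52]{EM} P. Erd\H{o}s and L. Mirsky, \emph{The distribution of values of the divisor function $d(n)$}, Proc. London Math. Soc. (3) \textbf{2} (1952), 257--271.

\bibitem[EP78]{EP} P. Erd\H{o}s and C. Pomerance, \emph{On the largest prime factors of $n$ and $n+1$}, Aequationes Math. \textbf{17} (1978), 311--321.

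\bibitem[Erd76]{Er} P. Erd\H{o}s, \emph{Problems and results on number theoretic properties of consecutive integers and related questions}, Proc. Fifth Manitoba Conference on Numerical Mathematics, 1976, pp.~25--44.

\bibitem[Gal70]{Gal} P. X. Gallagher, \emph{A large sieve density estimate near $\sigma=1$}, Invent. Math. \textbf{11} (1970), 329--339.

\bibitem[GGPY11]{GGPY} D. A. Goldston, S. W. Graham, J. Pintz, and C. Y. Y{\i}ld{\i}r{\i}m, \emph{Small gaps between almost primes, the parity problem, and some conjectures of Erd\H{o}s on consecutive integers}, Int. Math. Res. Not. IMRN (2011), no.~7, 1439--1450.

\bibitem[HB84]{HB} D. R. Heath-Brown, \emph{The divisor function at consecutive integers}, Mathematika \textbf{31} (1984), 141--149.

\bibitem[HR21]{HR} H. A. Helfgott and M. Radziwi{\l}{\l}, \emph{Expansion, divisibility and parity}, arXiv:2103.06853.

\bibitem[Hug26]{Hug} S. D. Hughes, \emph{Two-point Chowla and multiplicative functions at shifted primes}, arXiv:2612.15815.

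\bibitem[IK04]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ., vol.~53, 2004.

\bibitem[MR16]{MR} K. Matom\"aki and M. Radziwi{\l}{\l}, \emph{Multiplicative functions in short intervals}, Ann. of Math. (2) \textbf{183} (2016), 1015--1056.

\bibitem[NPP74]{NPP} C. Nelson, D. E. Penney, and C. Pomerance, \emph{714 and 715}, J. Recreational Math. \textbf{7} (1974), 87--89.

\bibitem[Ope26a]{OAIa} OpenAI, \emph{Weighted dilation graphs, smooth shifted primes and totient fibers}, preprint (24 September 2026), \url{https://github.com/openai/math}.

\bibitem[Ope26b]{OAIb} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint (30 September 2026), \url{https://github.com/openai/math}.

\bibitem[Pil23]{Pil} C. Pilatte, \emph{Improved bounds for the two-point logarithmic Chowla conjecture}, arXiv:2310.19357.

\bibitem[Sch67]{Sch} A. Schinzel, \emph{On two theorems of Gelfond and some of their applications}, Acta Arith. \textbf{13} (1967), 177--236.

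\bibitem[SP03]{SP} J.-C. Schlage-Puchta, \emph{The equation $\omega(n)=\omega(n+1)$}, Mathematika \textbf{50} (2003), 99--101.

\bibitem[Tao16]{Tao} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016), e8.

\bibitem[Wal26]{Wal} M. N. Walsh, \emph{Shifted convolutions of divisor functions}, arXiv:2610.40439.

\end{thebibliography}

\end{document}
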